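\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\KK}{\mathbf K}
\newcommand{\hh}{\widehat h}
\newcommand{\hmin}{h_{\min}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}}
\title{Uniform Boundedness of Preperiodic Points over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be an extension of $k(t)$ of degree at most $\gamma$, where $k$ is
any field. We prove that a non-isotrivial rational map of degree $d\ge2$
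over $K$ has at most $B(d,\gamma)$ preperiodic points in $\PP^1(K)$. This
settles the Morton--Silverman conjecture for the projective line over
function fields, in every characteristic. We also prove the dynamical Lang
height conjecture in this setting. The main tool is an incidence inequality
for curves of arbitrary degree, obtained by interpolating with the slope as
an extra variable, as in Lewko's proof of the Szemer\'edi--Trotter theorem
in arbitrary fields. As an application we prove Poonen's uniform
boundedness conjecture for torsion of Drinfeld modules of every rank.
\end{abstract}

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p\ge0$, and let
$K$ be a finite extension of $k(t)$, of genus $g$. The gonality of $K$ is
the least value of $[K:k(u)]$ for $u\in K\setminus k$. Places $v$ of $K$ are
normalized to have value group $\mathbb Z$, and the height of a projective
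point is
\[
 h(a_0:\dots:a_n):=-\sum_v\min_iv(a_i).
\]
Let $f\in K(y)$ be a rational map of degree $d\ge2$, with iterates $f^j$.
A point is preperiodic if its orbit is finite. Write $h(f)$ for the height
of the coefficient vector of $f$, and $\hmin(f)$ for the least height of a
conjugate of $f$ under $\mathrm{PGL}_2(K)$. The canonical height
$\hh_f(x):=\lim_j d^{-j}h(f^j(x))$ is invariant under change of coordinate,
vanishes at preperiodic points, and satisfies $|\hh_f-h|\lesssim_d h(f)$.
Here $A\lesssim B$ and $A=O(B)$ mean $|A|\le CB$, where $C$ depends only on
the indicated parameters. We put $a_+:=\max\{a,0\}$.

Morton and Silverman \cite{MS} conjectured that over a number field the
number of rational preperiodic points is bounded in terms of $d$ and the
degree of the field. Silverman \cite[Conjecture~4.98]{Sil} conjectured,
following Lang, that every other rational point has canonical height at
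least a fixed multiple of the height of the map. Both conjectures have
function field forms; see \cite{DP,Looper}.

Over a function field one class of maps must be excluded. If $\hmin(f)=0$,
then $f$ is conjugate to a map defined over $k$, and it has infinitely many
rational preperiodic points. We prove both conjectures for all other maps.

\begin{theorem}\label{thm:main}
For all $d\ge2$ and $\gamma\ge1$ there are $B=B(d,\gamma)$ and
$\varepsilon=\varepsilon(d,\gamma)>0$ with the following property. Let $K$
be a function field of gonality at most $\gamma$ over an algebraically
closed field of any characteristic, and let $f\in K(y)$ have degree $d$ and
$\hmin(f)>0$. Then $f$ has at most $B$ preperiodic points in $\PP^1(K)$, and
every other point $x\in\PP^1(K)$ satisfies
\[
 \hh_f(x)\ge\varepsilon\,\hmin(f).
\]
\end{theorem}

Wildly ramified and inseparable maps are included. The degree of the minimal
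resultant of $f$ and its height in moduli are both $O_d(\hmin(f))$, so the
second assertion contains the usual form of the height conjecture. The proof
does not give explicit values of $B$ and $\varepsilon$, and it does not
apply to number fields or to $\PP^N$ with $N\ge2$.

For a single non-isotrivial map, finiteness was proved by Benedetto
\cite{Ben05} for polynomials and by Baker \cite{Baker09} in general.
Benedetto \cite{Ben07} bounded the number of preperiodic points of a
polynomial in terms of its number of bad places. Doyle and Poonen \cite{DP}
proved uniform boundedness for the family $y^d+c$ when $p\nmid d$. Ji and
Xie \cite{JX} treated fixed one-parameter families in characteristic zero.
Looper \cite{Looper} proved both conjectures for polynomials in
characteristic zero, assuming a higher-dimensional analogue of the $abc$
conjecture. For the parallel questions on elliptic curves see
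\cite{Abr,HS,Poonen07}, and for abelian varieties see Looper and Yap
\cite{LY}. As far as we know, no unconditional bound valid for all maps of a
given degree was available over any function field.

We follow Looper in playing the equidistribution of small points at bad
places against a Diophantine inequality. The inequality we use is
unconditional, and comes from incidence geometry. Regard each $x\in K$ as a
curve, namely its graph. At a bad place, many points of small canonical
height agree to high order, so their graphs pass through common points and
common infinitely near points. Theorem~\ref{thm:incidence} says that such
rich points account for a limited share of the intersections, unless half of
the curves solve one first-order differential equation of low degree. Its
shape is that of Hirzebruch's inequality for complex lines \cite{Hir}.

The idea behind this inequality is taken from Lewko's proof of the
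Szemer\'edi--Trotter theorem in arbitrary fields \cite{Lewko} (a similar
theorem was found by Miao and Xie \cite{MX}). Lewko interpolates a
polynomial in the two plane variables and a slope variable, and shows that
it vanishes to high order along a line of arbitrary slope through each rich
point. We impose this vanishing, repeat it at infinitely near points, and
deduce that the polynomial vanishes along the curves. Conditions of this
kind at ordinary points also underlie the Reed--Solomon decoding algorithm
of \cite{BCPZZ}. Confining curves by a symmetric differential goes back to
Bogomolov \cite{Bog}.

Section~\ref{sec:warmup} carries out the construction for one family of
quadratic polynomials. Section~\ref{sec:incidence} proves the incidence
inequality, and Section~\ref{sec:dynamics} supplies the dynamical input.
Section~\ref{sec:proof} combines them to prove Theorem~\ref{thm:main} for
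fields of bounded genus, and Appendix~\ref{app:gonality} passes from genus
to gonality. Section~\ref{sec:examples} discusses the hypotheses.

Section~\ref{sec:applications} contains the applications. Over a global
function field the Morton--Silverman bound holds for all rational maps,
isotrivial or not. It follows that the torsion of a Drinfeld module is
bounded in terms of its coefficient ring, its rank, and the degree of its
field of definition. Poonen \cite{Poonen97} conjectured this and proved it
in rank one; see P\'al \cite{Pal} for a case of rank two.

\section{A warm-up with quadratic polynomials}\label{sec:warmup}

Let $c\in\mathbb C[t]$ be squarefree of degree $H\ge1$, and let
$f(y)=y(y-1)/c$. We show that all preperiodic points $x\in\mathbb C(t)$
solve one differential equation $S(t,x,x')=0$ whose degree in $x,x'$ is
bounded independently of $c$. Nothing in this section is needed later.

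Such an $x$ is a polynomial of degree at most $H$, since otherwise one of
its poles grows under iteration. Let $\pi=t-t_0$, where $t_0$ is a root of
$c$. The identity $x(x-1)=cf(x)$ shows that $x\equiv0$ or $1$ modulo $\pi$,
and that this residue and $f(x)\bmod\pi^a$ determine $x\bmod\pi^{a+1}$. Thus
the preperiodic points occupy at most $2^a$ classes modulo $\pi^a$.

\step{The local condition.}
Let $S(t,y,z)$ have degree at most $4$ in the slope variable $z$. If
$x=c_0+\pi u$ with $c_0\in\mathbb C$, then $x'=u+\pi u'$. We therefore ask
that
\begin{equation}\label{eq:local}
 \pi^m\mid S(t,\,c_0+\pi u,\,u+\pi w),
\end{equation}
with $u,w$ indeterminates. At $w=0$ this is vanishing to order $m$ along the
line of arbitrary slope $u$ through $(t_0,c_0)$, which is the divisibility
in \cite{Lewko}. The quotient by $\pi^m$ has degree at most $4$ in $w$, so
we can impose the same condition on it for the next digit of $x$. By
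Lemma~\ref{lem:mult} below, each step with $m\ge8$ costs at most
$\frac52(m^2-3m)+30$ linear conditions.

\step{Counting coefficients.}
Put $D=2^{13}$. At each root of $c$, impose the condition with $m_a=D/2^a$
on each occupied class modulo $\pi^a$, for $1\le a\le10$. The number of
conditions is at most
\[
 H\sum_{a=1}^{10}2^a\Bigl(\frac52(m_a^2-3m_a)+30\Bigr)\le\frac52HD^2-67HD.
\]
Allow the monomials $t^iy^\alpha z^\beta$ with $\beta\le4$ and
$i+H(\alpha+\beta)<H(D-8)$. There are at least
$\frac52H(D-12)^2\ge\frac52HD^2-60HD$ of them, so a nonzero $S$ exists. For
preperiodic $x$, the polynomial $S(t,x,x')$ has degree less than $H(D-8)$
and vanishes to order $\sum_am_a=D-8$ at $H$ points. Hence it is zero.

The leading terms of the two counts agree, so the outcome is decided by the
terms of size $HD$. Without $z$ a step would cost $\frac12(m^2+m)$
conditions, and each level of the tree would work against us. With $z$ the
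linear term is negative, and enough levels give a solution.

\section{The multiplicity lemma and the incidence inequality}\label{sec:incidence}

\begin{lemma}\label{lem:mult}
Let $m\ge8$ and $c\in k$. Among the polynomials $T\in k[[\pi]][y,z]$ of
degree at most $4$ in $z$, those with $\pi^m\mid T(c+\pi u,u+\pi w)$ form a
$k$-subspace of codimension at most $\frac52(m^2-3m)+30$.
\end{lemma}

\begin{proof}
After translating $y$ we may take $c=0$. Multiples of $\pi^m$ satisfy the
condition, so we may work in $k[\pi,y,z]$. For $i,\alpha\ge0$ and
$0\le\beta\le4$ put $j=\min\{i,\beta\}$ and
\[
 T_{i\alpha\beta}:=\pi^{i-j}y^\alpha z^{\beta-j}(\pi z-y)^j.
\]
The term of highest degree in $z$ is $\pi^iy^\alpha z^\beta$, so these
polynomials form a basis. The substitution sends $\pi z-y$ to $\pi^2w$, and
hence $T_{i\alpha\beta}$ to a multiple of $\pi^{i+\alpha+j}$. For fixed
$\beta$, the number of pairs $(i,\alpha)$ with $i+\alpha+j<m$ is
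\[
 \sum_{i<\beta}(m-2i)+\binom{m-2\beta+1}2=\binom{m+1}2-\beta m+\beta^2.
\]
Summing over $0\le\beta\le4$ gives the bound.
\end{proof}

A vector is \emph{primitive} at $v$ if the least valuation of its entries is
zero. For $x,x^*\in\PP^1(K)$ with primitive coordinate vectors
$\tilde x,\tilde x^*$, put $\lambda_v(x,x^*):=v(\tilde x\wedge\tilde x^*)$.
A \emph{disc} of depth $a\ge1$ at $v$ is a class of the equivalence relation
$\lambda_v\ge a$. Discs are the points, ordinary or infinitely near, through
which graphs pass. By the product formula, the number of discs containing
two distinct points $x,x^*$ is
\begin{equation}\label{eq:bezout}
 \sum_v\lambda_v(x,x^*)=h(x)+h(x^*).
\end{equation}

\begin{theorem}\label{thm:incidence}
Suppose that $K/k(t)$ is separable. Let $X\subset K$ consist of $n$ elements
of height at most $H$, put $r_q:=|X\cap q|$ for each disc $q$, and let
$2\le r\le n$. Either some nonzero $S\in K[y,z]$ of degree at most $111n/r$
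vanishes at $(x,dx/dt)$ for at least $n/2$ elements $x\in X$, or
\begin{equation}\label{eq:incidence}
 \sum_{r_q\ge r}r_q\le2220\Bigl(\frac1r\sum_{r_q<r}r_q(r_q-1)+n(H+g+1)\Bigr).
\end{equation}
\end{theorem}

\begin{proof}
Call $q$ rich if $r_q\ge r$. Write $nA$ for the left side of
\eqref{eq:incidence}, $P$ for the sum on the right, and $\bar h$ for the
mean height of $X$. We may assume that $A>30H+10g+70$. By \eqref{eq:bezout},
\begin{equation}\label{eq:pairs}
 \sum_{q\ni x}(r_q-1)=(n-2)h(x)+n\bar h\quad(x\in X),\qquad
 \sum_qr_q(r_q-1)\le2n^2\bar h.
\end{equation}
In particular there are finitely many rich discs. Put
\[
 D:=\lceil110n/r\rceil,\qquad\theta:=D/n\le111/r,\qquad
 b:=\lceil D\bar h-A/10\rceil.
\]

\step{The space of polynomials.}
Fix a place $v_0$. Consider expressions
\[
 S=\sum_{\beta\le4,\ \alpha+2\beta\le D}s_{\alpha\beta}\,y^\alpha(dy)^\beta,
\]
where $s_{\alpha\beta}$ is a differential of weight $4-\beta$ on $K$, of
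order at least $-b$ at $v_0$ and regular elsewhere. There are $5(D-3)$ pairs
$(\alpha,\beta)$. By Riemann--Roch each coefficient ranges over a $k$-space
of dimension at least $b-g-7$. So these expressions form a space of
dimension at least
\begin{equation}\label{eq:unknowns}
 5D^2\bar h-15D\bar h-5D(A/10+g+7)>5D^2\bar h-DA.
\end{equation}

\step{The conditions.}
For rich $q$ put $a_q:=\theta(r_q-1)\ge55$ and $m_q:=\lceil a_q\rceil$. Let
$\pi$ be a uniformizer at $v$. Write
$S=\pi^{-b_v}(d\pi)^4S_v(y,dy/d\pi)$, where $b_{v_0}=b$ and $b_v=0$
otherwise. Then $S_v$ and $S_v^\infty:=y^DS_v(1/y,-z/y^2)$ lie in
$k[[\pi]][y,z]$ and have degree at most $4$ in $z$.

A disc $q$ of depth $a$ is given by an expansion
$c_0+\dots+c_{a-1}\pi^{a-1}+\pi^au$ of $x$, with $c_i\in k$ and $u$
integral. For discs whose elements have a pole at $v$ we expand $1/x$
instead. The parent of a rich disc is rich. So we may define, by increasing
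depth,
\[
 S_q(u,w):=\pi^{-m_q}T(c_{a-1}+\pi u,\,u+\pi w),
\]
where $T$ is the polynomial attached to the parent of $q$. In depth one $T$
is $S_v$ or $S_v^\infty$, according to the expansion used. We require each
$S_q$ to have integral coefficients. Given the earlier requirements,
Lemma~\ref{lem:mult} shows that the one at $q$ imposes at most
\[
 \tfrac52\bigl((m_q-1)^2-m_q-1\bigr)+30\le\tfrac52a_q^2-2a_q
\]
linear conditions. By \eqref{eq:pairs} and $r_q-1\ge r_q/2$, the total is at
most $5D^2\bar h-DA$. By \eqref{eq:unknowns} a nonzero $S$ satisfies them
all.

\step{Restricting to a curve.}
Let $x\in X$, and let $S(x)$ be the differential of weight $4$ obtained by
putting $y=x$. Follow the rich discs containing $x$ at $v$. The last
coordinate $u$ and its derivative $du/d\pi$ are integral, so
\[
 \operatorname{ord}_vS(x)\ge-b_v-D\,(-v(x))_++\sum_{q\ni x\text{ rich at }v}m_q.
\]
If $S(x)\ne0$, its orders sum to $8g-8$, and therefore
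\[
 \sum_{q\ni x\text{ rich}}m_q\le8g-8+b+Dh(x).
\]
Let $\ell(x)$ be the sum of $r_q-1$ over the discs $q\ni x$ that are not
rich. By \eqref{eq:pairs} the left side is at least
$Dh(x)-2\theta h(x)+D\bar h-\theta\ell(x)$. Hence
\[
 A/10\le\theta\ell(x)+111H+8g.
\]
Since $\sum_x\ell(x)=P$, at least $n/2$ elements have $\ell(x)\le2P/n$. If
$S(x)\ne0$ for one of them, the last display gives \eqref{eq:incidence}.
Otherwise $S/(dt)^4$ is the required polynomial.
\end{proof}

For later use, define for an $n$-element set $X$ and $D\ge1$
\[
 A_v(X,D):=\frac1n\sum_{\substack{q\text{ at }v\\r_q\ge\max\{2,n/D\}}}r_q,
 \qquad A(X,D):=\sum_vA_v(X,D).
\]

\section{Three dynamical lemmas}\label{sec:dynamics}

\subsection{A determinant}

Let $v$ be a discrete valuation on a field over which $f$ is defined. Write
$f=F_0/F_1$, where $F=(F_0,F_1)$ is a pair of binary forms of degree $d$
with primitive coefficient vector, and put $R_v:=v(\Res F)$. The valuation
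of a vector is the least valuation of its entries. For primitive $\tilde x$
we have $0\le v(F(\tilde x))\le R_v$. Consequently
$G_v(x):=-\lim_jd^{-j}v(F^j(\tilde x))$ exists, and
\begin{equation}\label{eq:escape}
 |v(F^j(\tilde x))+d^jG_v(x)|\le R_v,\qquad
 \lambda_v(f(x),f(x^*))\ge\lambda_v(x,x^*)-2R_v.
\end{equation}
The Arakelov--Green function of $f$ is
\[
 \Gamma_v(x,x^*):=\lambda_v(x,x^*)+G_v(x)+G_v(x^*)+\frac{R_v}{d(d-1)}.
\]

Let $s\ge1$ and $m=d^s$. Let $\Phi_s$ be the vector of the $m$ forms
\[
 \prod_{j<s}(F^j)_0^{\alpha_j}(F^j)_1^{d-1-\alpha_j},\qquad0\le\alpha_j<d.
\]
They are linearly independent, because $1,y,\dots,y^{d-1}$ is a basis of the
field of rational functions in $y$ over the subfield generated by $f(y)$. So
they form a basis of the forms of degree $m-1$. For a set $Y$ of $m$
rational points, let $\delta_v(Y)\ge0$ be the valuation of the determinant
whose rows are the vectors $\Phi_s(x)$, $x\in Y$, scaled to be primitive.
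Over $K$ the product formula gives
\begin{equation}\label{eq:global}
 \sum_vR_v=2d\,h(f),\qquad
 \sum_v\delta_v(Y)=\sum_{x\in Y}h(\Phi_s(x)),\qquad
 h(\Phi_s(x))=(d-1)\sum_{j<s}h(f^j(x)).
\end{equation}
The next lemma is a variant of an argument of Baker \cite{Baker06}.

\begin{lemma}\label{lem:det}
With this notation,
\begin{align}
 \sum_{x\ne x^*\in Y}\Gamma_v(x,x^*)&=2\delta_v(Y)+O_d(msR_v),\label{eq:energy}\\
 \sum_{q\text{ at }v}(|Y\cap q|-1)_+&\le\delta_v(Y)+2msR_v.\label{eq:tree}
\end{align}
\end{lemma}

\begin{proof}
Enumerate $Y$ as $y_1,\dots,y_m$. Then
$\det(\Phi_s(\tilde y_i))=c\prod_{i<j}\tilde y_i\wedge\tilde y_j$, where $c$
is an integer polynomial in the coefficients of $F$, homogeneous of degree
$m\bigl(\frac{m-1}{d-1}-s\bigr)$. Over every field, $c\ne0$ whenever
$\Res F\ne0$. The resultant is irreducible of degree $2d$, so $c$ is a power
of it up to sign, and
\[
 2v(c)=\frac{m(m-1)}{d(d-1)}R_v-\frac{ms}dR_v.
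\]
By \eqref{eq:escape},
$v(\Phi_s(\tilde x))=(d-1)\sum_{j<s}v(F^j(\tilde x))=-(m-1)G_v(x)+O_d(sR_v)$.
These formulas give \eqref{eq:energy}.

For $i\ge2$ choose $i^*<i$ maximizing $l_i:=\lambda_v(y_i,y_{i^*})$. Then
$l_i$ counts the discs at $v$ that contain $y_i$ and an earlier point, so
$\sum_il_i$ is the left side of \eqref{eq:tree}. By \eqref{eq:escape},
$\lambda_v(f^j(y_i),f^j(y_{i^*}))\ge l_i-2sR_v$ for $j<s$. Thus the
primitive row $i$ differs from a multiple of row $i^*$ by a vector of
valuation at least $l_i-2sR_v$. Subtracting these multiples, starting from
the last row, proves \eqref{eq:tree}.
\end{proof}

\subsection{Rational orbits at a bad place}

We say that $f$ \emph{preserves a differential} if
\begin{equation}\label{eq:differential}
 \Delta\circ f=(f')^w\Delta
\end{equation}
for some nonzero rational function $\Delta$ and integer $w\ge1$. This means
that $(dy)^w/\Delta$ is invariant under $f$. The equation is linear in
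$\Delta$, so its solvability is unaffected by algebraic field extension.

Let $L=k((\pi))$ and $f\in L(y)$. Let $\mathsf P$ be the Berkovich line over
the completed algebraic closure of $L$. The components of
$\mathsf P\setminus\{\zeta\}$ are called directions at $\zeta$. We use the
following facts from \cite[Chapters~8--10]{BR} and \cite{FRL}.
\begin{enumerate}
\item[(F1)] There is a Radon probability measure $\mu_f$ on $\mathsf P$,
whose support $J$ satisfies $f^{-1}(J)=J$, such that
$d^{-j}(f^j)^*\delta_\zeta\to\mu_f$ for every point $\zeta$ of type II. If
$f$ has good reduction in some coordinate, $\mu_f$ is the point mass at the
Gauss point of that coordinate. Otherwise $\mu_f$ has no atoms.
\item[(F2)] The kernel $\Gamma_v$ extends lower semicontinuously to
$\mathsf P\times\mathsf P$, and $\mu_f$ is the only probability measure of
energy at most zero. Hence the uniform measures on finite sets $Y$ converge
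to $\mu_f$ if $|Y|\to\infty$ and
$\sum_{x\ne x^*\in Y}\Gamma_v(x,x^*)=o(|Y|^2)$.
\item[(F3)] Let $\zeta$ have type II. In coordinates making $\zeta$ and
$f(\zeta)$ the Gauss points, $f$ has a nonconstant reduction $\bar f$. The
image of the direction indexed by $a$ contains the direction indexed by
$\bar f(a)$. Every segment starting at $f(\zeta)$ is the homeomorphic image
of a segment starting at $\zeta$. On the latter, $f$ stretches lengths
piecewise by positive integers, the first of which is a local multiplicity
of $\bar f$.
\end{enumerate}

\begin{lemma}\label{lem:local}
Let $x_j=f^j(x_0)$, $j\ge0$, be distinct points of $\PP^1(L)$, and put
$X_s:=\{x_j:j<d^s\}$. Suppose that $\delta_v(X_s)=o(d^{2s})$, that
$x_0,x_1,x_2$ have distinct reductions, and that some two of the $x_j$ have
the same reduction. Then
\begin{equation}\label{eq:deep}
 \lim_{D\to\infty}\liminf_{s\to\infty}A_v(X_s,D)=\infty.
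\end{equation}
Moreover $f$ is separable and preserves no differential.
\end{lemma}

\begin{proof}
By \eqref{eq:energy} and (F2), the sets $X_s$ equidistribute with respect to
$\mu_f$. Suppose that $f$ has good reduction in some coordinate. In that
coordinate $f$ does not increase distances. If two orbit points had the same
reduction there, the orbit would lie in finitely many closed discs of radius
less than one, contrary to (F1). So the reductions are all distinct. The
points $x_0,x_1,x_2$ then have distinct reductions in both coordinates, so
the two coordinates have the same Gauss point. This contradicts the last
hypothesis. Thus $\mu_f$ has no atoms.

The support $J$ lies in the closure of $\PP^1(L)$. Since $L$ is complete and
discretely valued, this closure consists of $\PP^1(L)$ and \emph{vertices},
namely the Gauss point and the type II points of our discs. Distances
between vertices are integers. Identify each disc with the direction
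containing it at the vertex of its parent. Vertices have measure zero and
directions are open. By inner regularity and induction on $a$, countably
many discs of depth $a$ therefore carry all of $\mu_f$. Finitely many of
them carry more than half, and each of these can be taken to have measure
greater than $1/D$ for some $D$. Equidistribution gives
$\liminf_sA_v(X_s,D)\ge a/2$, which proves \eqref{eq:deep}.

Call a type II point a \emph{branch point} if at least three directions
there meet $J$. Branch points are vertices. A nested sequence of discs of
positive measure shrinks to a point of $J\cap\PP^1(L)$, and their measures
tend to zero. So there are infinitely many branch points, and
$J\cap\PP^1(L)$ is infinite. By (F1) and (F3), preimages of branch points
are branch points.

Choose distinct branch points $\zeta,\zeta_1$ at the least possible
distance. Let $f^j(\zeta')=\zeta$, and lift $[\zeta,\zeta_1]$ under $f^j$ to
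a segment starting at $\zeta'$. The lift joins two distinct branch points,
so it cannot be shorter than $[\zeta,\zeta_1]$. By (F3), the reduction of
$f^j$ at $\zeta'$ has a point of multiplicity one. This reduction is
therefore separable, and so is $f$.

Suppose finally that $\omega=(dy)^w/\Delta$ is invariant. For $\eta$ of type
II, let $\|\omega\|_\eta$ be the Gauss norm of the coefficient of $\omega$
in a coordinate with Gauss point $\eta$. The derivative of a map with
separable reduction has Gauss norm one. Hence $\|\omega\|_\eta$ is well
defined, and $\|\omega\|_{\zeta'}=\|\omega\|_\zeta$ for every iterated
preimage $\zeta'$ of $\zeta$. Choose $a\in J\cap L$ that is neither a zero
nor a pole of $\Delta$. On a small open disc about $a$, a type II point
$\eta$ of radius $\varrho$ has
$\|\omega\|_\eta=\varrho^w/|\Delta(a)|<\|\omega\|_\zeta$. By (F1) this disc
contains an iterated preimage of $\zeta$, a contradiction.
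\end{proof}

\subsection{Differential equations along an orbit}

\begin{lemma}\label{lem:ode}
Let $\KK$ be a field with a derivation $\partial$. Let $f\in\KK(y)$ be a
separable map of degree $d\ge2$ that preserves no differential. Let
$x_j=f^j(x_0)$, $j\ge0$, be distinct elements of $\KK$ with $f'(x_j)\ne0$.
Suppose that for some $D$ and infinitely many $n$, a nonzero polynomial of
degree at most $D$ vanishes at $P_j:=(x_j,\partial x_j)$ for at least $n/2$
indices $j<n$. Then there is $V\in\KK[y]$ of degree at most $2$ with
$\partial x_j=V(x_j)$ for all $j$.
\end{lemma}

\begin{proof}
Let $\Omega$ be an algebraic closure of $\KK$, and let $f^\partial$ be the
derivative of $f$ with respect to its coefficients. The rational map
\[
 \Psi(y,z):=(f(y),\,f'(y)z+f^\partial(y))
\]
is regular at $P_j$ and sends it to $P_{j+1}$.

We first use a return time argument, as in \cite{BGT}. For large $n$ as in
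the hypothesis, an irreducible curve $Z$ of degree at most $D$ contains
$P_j$ for at least $n/(2D)$ indices $j<n$. Some $e\le8D$ then satisfies
$P_j,P_{j+e}\in Z$ for $\gtrsim_Dn$ indices. When $n$ is large, B\'ezout's
theorem gives $\Psi^e(Z)\subseteq Z$. So the Zariski closure of the sequence
$(P_j)$ has dimension one. Its curves are not vertical, and $\Psi$ maps each
of them dominantly to one of them. Let $Q\in\Omega(y)[z]$ be the monic
squarefree polynomial defining their union. Comparing degrees in $z$ gives
\begin{equation}\label{eq:invariant}
 Q(f(y),f'(y)z+f^\partial(y))=f'(y)^{\deg_zQ}\,Q(y,z).
\end{equation}

Let $V_1,\dots,V_l$ be the distinct roots of $Q$ in an algebraic closure of
$\Omega(y)$. If $l\ge2$, some power of $\prod_{i\ne j}(V_i-V_j)$ lies in
$\Omega(y)$, and by \eqref{eq:invariant} it satisfies
\eqref{eq:differential}. So $l=1$ and $Q=z^w-V(y)$, where $w$ is $1$ or a
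power of the characteristic. If $w>1$, then $V'\ne0$ because $Q$ is
squarefree. Differentiating $V\circ f=(f')^wV+(f^\partial)^w$ in $y$ gives
$V'\circ f=(f')^{w-1}V'$, which is again excluded. Thus $w=1$, and
\begin{equation}\label{eq:field}
 V\circ f=f'V+f^\partial.
\end{equation}
We have $\partial x_j=V(x_j)$ for all large $j$, so $V\in\KK(y)$.

Extend $\partial$ to a derivation $\xi$ of $\KK(y)$ with $\xi y=V$. By
\eqref{eq:field}, $\xi(R\circ f)=(\xi R)\circ f$ for all $R\in\KK(y)$. Let
$E$ be the effective divisor on $\PP^1_\KK$ whose coefficient at a closed
point is the largest pole order of $\xi R$, over all $R$ regular at that
point. This is the pole order of $V$ at a finite point, and of $V/y^2$ at
infinity. The commutation relation gives $E\ge f^*E$. Taking degrees shows
that $E=0$, so $V$ is a polynomial of degree at most $2$. Finally
\eqref{eq:field} gives
$\partial x_{j+1}-V(x_{j+1})=f'(x_j)(\partial x_j-V(x_j))$, so the equation
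holds for every $j$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

It is enough to prove the following statement about one orbit.

\begin{proposition}\label{prop:orbit}
For all $d\ge2$ and $\gamma\ge1$ there are $N$ and $\varepsilon>0$ such that
the following holds. If $K$ has gonality at most $\gamma$, $f\in K(y)$ has
degree $d$, $x\in\PP^1(K)$, and $x,f(x),\dots,f^{N-1}(x)$ are distinct, then
$\hh_f(x)\ge\varepsilon\,\hmin(f)$.
\end{proposition}

Indeed, this gives the height bound at once. If $\hmin(f)>0$, it also shows
that every rational preperiodic point solves $f^i(x)=f^j(x)$ for some
$i<j<N$. Each such equation has at most $d^i+d^j$ solutions.

\begin{proof}[Proof of Proposition~\ref{prop:orbit}]
Let $\gamma$ be the least gonality bound for which the proposition fails in
some degree $d$. Implied constants may depend on $d$ and $\gamma$.

\step{Normalizing the orbit.}
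For each $\nu\ge2d+3$ take a counterexample with $N=2d(\nu+1)$ and
$\varepsilon=d^{-N}/\nu$. A separable map has at most $2d-2$ critical
points. So we obtain consecutive distinct iterates $x_0,\dots,x_{\nu-1}$
with $\hh_f(x_j)<\hmin(f)/\nu$, none of which is critical if $f$ is
separable. Choose the coordinate so that $x_0,x_1,x_2\in k$ and no $x_j$ is
infinite.

The $2d+1$ linear equations $F_0(x_j,1)=x_{j+1}F_1(x_j,1)$, $0\le j\le2d$,
determine $F$ up to a scalar, since two solutions give a polynomial of
degree at most $2d$ with $2d+1$ roots. Thus $f$ and its orbit are defined
over $k(x_0,\dots,x_{2d+1})$, which is larger than $k$ because $\hmin(f)>0$.
Replace $K$ by this subfield. This divides all heights by the same number
and does not increase the gonality \cite[Proposition~A.1]{Poonen07}. Put
$H:=h(f)\ge1$, computed in the new field and coordinate. Then
\begin{equation}\label{eq:heights}
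 \hh_f(x_j)\le H/\nu,\qquad h(x_j)\lesssim H\quad(j<\nu),\qquad
 H\lesssim\max_{j\le2d+1}h(x_j),
\end{equation}
the last by Cramer's rule.

Choose $t$ with $[K:k(t)]$ minimal. Then $t$ is not a $p$-th power, so
$K/k(t)$ is separable. A general $k$-linear combination $u$ of
$x_0,\dots,x_{2d+1}$ satisfies $K=k(t,u)$, and Riemann's inequality gives
\begin{equation}\label{eq:genus}
 g\le\gamma\,h(u)\lesssim H.
\end{equation}

Fix a nonprincipal ultrafilter on the indices $\nu$. From now on, assertions
hold for almost all $\nu$, and limits and the notation $o(H)$ refer to this
ultrafilter. The ultraproduct $\KK$ of the fields $K$ carries the derivation
$\partial=d/dt$, a map $f$ of degree $d$, and an infinite orbit
$(x_j)_{j\ge0}$. Put $X_s:=\{x_j:j<d^s\}$.

Let $\Sigma$ be the set of places at which two of $x_0,\dots,x_{2d+1}$ have
the same reduction. The main claim is that
\begin{equation}\label{eq:claim}
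 |\Sigma|=o(H).
\end{equation}
Suppose instead that $|\Sigma|\ge cH$ for a fixed $c>0$.

\step{Many rich discs.}
The normalized counting measures on the sets $\Sigma$ induce a countably
additive probability measure on their ultraproduct \cite{Loeb}. For
nonnegative functions, the integral of the limit is at most the limit of the averages. By \eqref{eq:bezout}, \eqref{eq:global} and
\eqref{eq:heights}, the limits of $R_v$ and $\lambda_v(x_i,x_j)$, $i\ne j$,
are integrable, and that of $\delta_v(X_s)$ has integral $O(sd^s/c)$. So for
almost every $v$ they are all finite, and
$\sum_sd^{-3s/2}\delta_v(X_s)<\infty$.

Fix such a $v$. Expand the primitive coefficients of $f$ and the primitive
coordinates of the $x_j$ as power series in a uniformizer, and pass to the
ultraproduct coefficient by coefficient. We obtain a map of degree $d$ over
$\mathbf k((\pi))$, where $\mathbf k$ is the ultraproduct of the constant
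fields, and an infinite orbit. Finite valuations are preserved, so the
hypotheses of Lemma~\ref{lem:local} hold.

Two consequences follow. First, $f\in\KK(y)$ is separable and preserves no
differential. Indeed, the identity $f'=0$ would pass to $\mathbf k((\pi))$.
So would \eqref{eq:differential}, after scaling the numerator and
denominator of $\Delta$ to be primitive. Second, \eqref{eq:deep}, Fatou's
lemma and monotone convergence give
\begin{equation}\label{eq:many}
 \lim_{D\to\infty}\liminf_{s\to\infty}\lim_\nu\frac{A(X_s,D)}H=\infty.
\end{equation}

\step{Slow growth.}
Fix $s$, put $n=d^s$, and write $A(D)=A(X_s,D)$ and $r_q=|X_s\cap q|$. Let
$m$ be the least power of $d$ that is at least $\min\{2D,n\}$, and let $Y$
be a random $m$-element subset of $X_s$. If $r_q\ge\max\{2,n/D\}$, the
expectation of $(|Y\cap q|-1)_+$ is at least $mr_q/n-1\ge mr_q/(2n)$.
Summing \eqref{eq:tree} over $v$ and using \eqref{eq:global} and
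\eqref{eq:heights}, we get $A(D)\lesssim H\log(2D)$. Consequently
\begin{equation}\label{eq:slow}
 M(D):=\sum_{r_q\ge2}\frac{r_q}n\min\Bigl\{1,\frac{Dr_q}n\Bigr\}
 \le\sum_{j\ge0}2^{1-j}A(2^jD)\lesssim H\log(2D),
\end{equation}
with a constant independent of $s$.

\step{Producing a differential equation.}
Let $2\le D\le n/2$, and suppose that \eqref{eq:incidence} holds for $X_s$
with $r=n/D$. The discs with $2\le r_q<n/D$ contribute $M(D)-A(D)$ to
$M(D)$, and half as much to $M(D/2)$. By \eqref{eq:genus} we obtain
\[
 M(D)\le C\bigl(M(D)-M(D/2)\bigr)+CH
\]
for a constant $C=C(d,\gamma)$. If $M(D/2)\ge2CH$, it follows that
$M(D)\ge(1+\frac1{2C})M(D/2)$.

By \eqref{eq:many} there is $D_0$ with $M(D_0)\ge2CH$ for all large $s$. By
\eqref{eq:slow} there is $l$, independent of $s$, such that this geometric
growth cannot hold at all of $D=2D_0,\dots,2^lD_0$. So for every large $s$,
Theorem~\ref{thm:incidence} gives a nonzero polynomial of degree at most
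$111\cdot2^lD_0$ vanishing at $(x,\partial x)$ for at least half of the
elements of $X_s$.

Lemma~\ref{lem:ode} now gives $V$ of degree at most $2$ with
$\partial x_j=V(x_j)$ for all $j$. The constants $x_0,x_1,x_2$ are three
roots of $V$, so $V=0$. Then $\partial$ vanishes on
$k(x_0,\dots,x_{2d+1})=K$, which is absurd. This proves \eqref{eq:claim}.

\step{The genus is large.}
Apply the M\"obius map over $k$ that sends $x_0,x_1,x_2$ to $\infty,0,1$,
and let $u_j$ be the image of $x_j$, for $3\le j\le2d+1$. The elements
$u_j$, $1-u_j$ and $u_i-u_j$, $i\ne j$, are units outside $\Sigma$. Mason's
theorem \cite{Mason} says that $h(u)\le2g-2+|\Sigma|$ whenever $u$ and $1-u$
are units outside $\Sigma$ and $du\ne0$. The $u_j$ generate $K$, so
$du_i\ne0$ for some $i$. For each $j$, the theorem then applies to $u_j$, or
else to both $u_i$ and $u_j/u_i$. By \eqref{eq:heights},
$H\lesssim g+|\Sigma|$. The set $\Sigma$ is nonempty since $u_i$ is
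nonconstant. So \eqref{eq:claim} gives
\begin{equation}\label{eq:large}
 H\to\infty,\qquad g\gtrsim H.
\end{equation}
This is already a contradiction for fields of bounded genus, and in
particular when $\gamma=1$. Appendix~\ref{app:gonality} shows that
\eqref{eq:large} contradicts the minimality of $\gamma$ in general.
\end{proof}

\section{Examples}\label{sec:examples}

The bound $B$ must depend on $\gamma$, since any finite set of preperiodic
points becomes rational over some finite extension. The height bound has the
right order. In a coordinate with $h(f)=\hmin(f)$, every $x\in k$ has
$\hh_f(x)\lesssim_d\hmin(f)$, and at most $B$ such points are preperiodic.

The first alternative in Theorem~\ref{thm:incidence} cannot be omitted. In
characteristic $p$ take $X=\{at+b:a,b\in\F_p\}$ and $r=p$. Every disc
containing two elements is rich, and the left side of \eqref{eq:incidence}
is at least $p^3$. So \eqref{eq:incidence} fails for large $p$. This is the
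configuration responsible for the term $mn/p$ in \cite{Lewko}, and its
members all solve $x^p-x=(t^p-t)\,dx/dt$.

Invariant differentials are plentiful in characteristic $p$. The map
$y^p+y$ preserves $dy$, and $y(y^p+t)$ preserves $dy/y$. This is why we
exclude them through Lemma~\ref{lem:local} and do not try to classify them.

\section{Applications}\label{sec:applications}

\subsection{Arbitrary constant fields}

Here $k$ is any field. A map is isotrivial if it is conjugate over
$\overline K$ to a map defined over $\bar k$.

\begin{corollary}\label{cor:global}
Let $[K:k(t)]\le\gamma$ and let $f\in K(y)$ have degree $d\ge2$. If $f$ is
not isotrivial, it has at most $B(d,\gamma)$ preperiodic points in
$\PP^1(K)$. If $k=\F_q$, then every $f$ has at most
$\max\{B(d,\gamma),q^\gamma+1\}$.
\end{corollary}

\begin{proof}
For the first assertion apply Theorem~\ref{thm:main} over $K\bar k$. If $f$
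is isotrivial, the cross-ratio of any four preperiodic points lies in
$\bar k$. For $k=\F_q$ the field $K\cap\bar k$ has at most $q^\gamma$
elements. Sending three rational preperiodic points to $0,1,\infty$ shows
that there are at most $q^\gamma+1$ of them.
\end{proof}

\subsection{Torsion of Drinfeld modules}

Let $\mathcal A$ be the ring of functions on a smooth projective curve over
$\F_q$ that are regular away from one closed point. Let $K_0$ be its
fraction field.

\begin{corollary}\label{cor:drinfeld}
For all $r,D\ge1$ there is $B'=B'(\mathcal A,r,D)$ such that every Drinfeld
$\mathcal A$-module $\phi$ of rank $r$, over an extension $K/K_0$ of degree
at most $D$, has at most $B'$ torsion points in $K$.
\end{corollary}

\begin{proof}
Fix a nonconstant $a\in\mathcal A$. The polynomial $\phi_a$ has degree
$|\mathcal A/a\mathcal A|^r\ge2$. A torsion point generates a finite module,
so it is preperiodic for $\phi_a$. Since $[K:\F_q(a)]\le D[K_0:\F_q(a)]$,
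Corollary~\ref{cor:global} applies.
\end{proof}

\appendix
\section{From genus to gonality}\label{app:gonality}

We keep the notation of Section~\ref{sec:proof} and derive a contradiction
from \eqref{eq:large}. Let $\widetilde K$ be the Galois closure of $K/k(t)$.
Its degree is at most $\gamma!$, so its Galois group, and the subgroup
fixing $K$, may be taken independent of $\nu$. Call two $k(t)$-embeddings
$\sigma,\tau:K\to\widetilde K$ \emph{dependent} if the sequence
$(x_j^\sigma,x_j^\tau)_{j\ge0}$ is not Zariski dense in the plane over the
ultraproduct. Each coordinate runs through distinct values, so elimination
shows that dependence is an equivalence relation. It is invariant under the
Galois group.

\subsection{Two conjugates are dependent}

Suppose that no two distinct embeddings are dependent. We show that
$g=o(H)$, contrary to \eqref{eq:large}.

Fix $\sigma\ne\tau$ and a large $m=d^s$. Write $\Phi_s(x)=(b_\alpha(x))$,
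where the $b_\alpha$ form a basis of the polynomials of degree less than
$m$. By density we can choose $m^2$ indices $j$ for which the square matrix
with rows $\Phi_s(x_j)^\sigma\otimes\Phi_s(x_j)^\tau$ is nonsingular. For a
place $w$ of $\widetilde K$, let $e_w\ge0$ be the valuation of its
determinant when the rows are made primitive. By \eqref{eq:global} and
\eqref{eq:heights},
\begin{equation}\label{eq:ew}
 \sum_we_w\lesssim m^2sH.
\end{equation}

Suppose that $w$ induces the same place $v$ of $K$ through $\sigma$ and
through $\tau$. Let $\pi$ be a uniformizer at $v$, and put
$\eta=\pi^\tau-\pi^\sigma$ and $\kappa_w(\sigma,\tau)=w(\eta)$. For all
other $w$ put $\kappa_w(\sigma,\tau)=0$. Let $D_i$ be the Hasse derivatives
with respect to $\pi$, and let $l=\lfloor(m/4)^{1/3}\rfloor$. For integral
$a$, Taylor's formula gives
\[
 a^\tau\equiv\sum_{i<l}(D_ia)^\sigma\eta^i\pmod{\eta^l}.
\]
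Choose $c_j\in K$ making $c_j\Phi_s(x_j)$ primitive at $v$. In each entry
$(c_jb_\alpha(x_j))^\sigma(c_jb_\beta(x_j))^\tau$, replace the second factor
by its truncated expansion. The new matrix is integral, and is congruent to
the old one modulo $\eta^l$.

Let $E_{i,i'}(x)$ be the coefficient of $T^{i'}$ in $(x(\pi+T)-x(\pi))^i$.
By the product and chain rules, every column of the new matrix is a linear
combination of the vectors
\[
 \Bigl(\bigl(c_j\,D_{i_1}(c_j)\,E_{i_2,i_3}(x_j)\,x_j^a\bigr)^\sigma\Bigr)_j,
 \qquad i_1,i_2,i_3<l,\quad a<2m.
\]
So its rank is at most $2ml^3\le m^2/2$. Expanding the determinant
multilinearly in the columns gives
$e_w\ge\frac12m^2l\,\kappa_w(\sigma,\tau)$. By \eqref{eq:ew},
$\sum_w\kappa_w(\sigma,\tau)\lesssim sH/l$.

For fixed $\sigma$ and $w$, the sum
$\sum_{\tau\ne\sigma}\kappa_w(\sigma,\tau)$ is the valuation of the
different of $K/k(t)$, since $\pi$ generates the completed local ring over
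that of $k(t)$. The Hurwitz formula therefore gives $g\lesssim sH/l$.
Letting $s\to\infty$ proves that $g=o(H)$.

\subsection{Descending to a subfield}

We now know that two distinct embeddings are dependent. The Galois elements
whose restriction to $K$ is dependent on the inclusion form a subgroup. Its
fixed field $K'$ satisfies $k(t)\subseteq K'\subsetneq K$, and all
$K'$-embeddings of $K$ are dependent on one another. Write $\KK'$ for the
ultraproduct of the fields $K'$.

\step{An invariant curve.}
Choose a basis $\alpha_1,\dots,\alpha_r$ of $K/K'$, and put
$\rho(\xi)=\sum_i\alpha_i\xi_i$. Write $x_j=\rho(P_j)$ with
$P_j\in(\KK')^r$. The vector of conjugates of $x_j$ is a fixed invertible
linear image of $P_j$, so the $P_j$ lie on a curve. Expanding
$f(\rho(\xi))$ in the basis gives a rational self-map of affine $r$-space
over $\KK'$, which is regular at $P_j$ and sends it to $P_{j+1}$. It acts on
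the finitely many curves in the Zariski closure of $(P_j)$. Choose a
periodic one, of period $e$. This curve has a dense set of rational points,
so it is geometrically integral.

Its smooth projective model $W$ is defined over a finite purely inseparable
extension of $\KK'$. We may take this extension to be $\KK'$ or
$(\KK')^{1/p^a}$. In either case it is an ultraproduct of function fields
$K''$ of gonality less than $\gamma$. Over it we have a morphism
$\varphi:W\to W$ and a rational point $P$ with infinite orbit. Over the
algebraic closure $\Omega$ of $\KK$ we have a nonconstant map
$\rho:W\to\PP^1$ with
\[
 \rho\circ\varphi=f^e\circ\rho,\qquad\rho(P)=x_i\quad\text{for some }i.
\]
Thus $\varphi$ and $f^e$ have the same degree and the same separable degree.

The map $f$ is not purely inseparable. Otherwise it would raise cross-ratios
to the power $d$. Then $d^ah(u_j)\lesssim H$ for every $a$, so that
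$h(u_j)=o(H)$, contrary to \eqref{eq:heights}. Hence $\varphi$ has separable
degree at least $2$, and the Hurwitz formula shows that $W$ has genus $0$ or
$1$.

\step{The small points.}
Extend the height on each $K$ to its algebraic closure. Heights computed in
$K''$ differ from these by a fixed factor. The elements of $\Omega$ of
height $o(H)$ form an algebraically closed subfield $\Omega_0$. If a map
$\psi$ of degree at least $2$ is defined over $\Omega_0$, then
$\hh_\psi(y)=o(H)$ exactly when $y\in\PP^1(\Omega_0)$.

Call $Q\in W(\Omega)$ \emph{small} if $\hh_f(\rho(Q))=o(H)$. The orbit of
$P$ consists of small points. We claim that $W$ has a model over $\Omega_0$
whose $\Omega_0$-points are exactly the small points.

If $W$ has genus $0$, identify it with $\PP^1$ over $K''$. Then
$\hh_f\circ\rho=(\deg\rho)\hh_\varphi$. By the minimality of $\gamma$,
Proposition~\ref{prop:orbit} applies to $\varphi$ and $P$, and gives
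$\hmin(\varphi)=o(H)$. So $\varphi$ is defined over $\Omega_0$ in a suitable
coordinate, and the claim follows.

If $W$ has genus $1$, first take a fixed point of $\varphi$ as origin, so
that $\varphi$ is an isogeny. Let $\hh$ be the N\'eron--Tate height of
degree one. For each $\nu$, the difference
$\hh_f\circ\rho-(\deg\rho)\hh$ is $O(1+\hh^{1/2})$, and composition with
$\varphi$ multiplies it by $d^e$. So it vanishes, and the small points form
a subgroup.

Now take the small point $P$ as origin. This gives an elliptic curve over
$K''$ whose small points are those of N\'eron--Tate height $o(H)$. The small
rational point $Q=\varphi(P)$ has infinite order, since otherwise the orbit
of $P$ would lie in a finite torsion subgroup. Let $\psi$ be the map of
degree $4$ induced by doubling on a Weierstrass coordinate $\mathsf x$. Then
$\mathsf x(Q)$ has an infinite orbit, and $\hh_\psi(\mathsf x(Q))=o(H)$. By
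the minimality of $\gamma$, the map $\psi$ is conjugate to a map over
$\Omega_0$. The image of the origin is a fixed point, so a further
conjugation over $\Omega_0$ moves it to infinity. The resulting coordinate
belongs to a Weierstrass equation over $\Omega$, and in the notation of
\cite[Chapter~III]{SilEC},
\[
 \psi(y)=\frac{y^4-b_4y^2-2b_6y-b_8}{4y^3+b_2y^2+2b_4y+b_6}.
\]
Thus $b_2,b_4,b_6,b_8$, and with them the $j$-invariant, lie in $\Omega_0$.
So the curve has a Weierstrass model over $\Omega_0$. The doubling map of
this model is defined over $\Omega_0$, which proves the claim.

\step{The contradiction.}
The fibers of $\rho$ over $x_0,x_1,x_2\in k$ consist of small points. Hence
the divisor of $(\rho-x_0)/(\rho-x_1)$ is supported on $W(\Omega_0)$, and
this function takes a nonzero value in $\Omega_0$ at a point of
$W(\Omega_0)$. It follows that $\rho$ is defined over $\Omega_0$. Every
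$x_j$ is the image of a small point, so $h(x_j)=o(H)$ for all $j$. This
contradicts \eqref{eq:heights}, and completes the proofs of
Proposition~\ref{prop:orbit} and Theorem~\ref{thm:main}.\qed

\end{document}
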